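\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{innerthm}{Theorem}
\newenvironment{mainthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\newtheorem{innercor}{Corollary}
\newenvironment{maincor}[1]{\renewcommand\theinnercor{#1}\innercor}{\endinnercor}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[prop]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\per}{per}
\newcommand{\FV}{\mathrm{FV}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\title[On linear isoperimetric inequalities]{On locality and propagation of linear isoperimetric inequalities}
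\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A linear isoperimetric inequality for $1$-cycles characterises hyperbolic groups. Kielak and Nowak asked for a geometric characterisation of such inequalities in other dimensions. We give two for exact groups: the inequality holds for $n$-cycles if and only if there is a Dehn algorithm for $n$-cycles, and if and only if the group carries no amenable volume-minimising pseudomanifold of dimension $n+1$. We also show that an exact group with a linear inequality in one dimension is of type $\FP_\infty$ and satisfies linear inequalities in all higher dimensions. For subgroups of groups of finite Assouad--Nagata dimension we obtain a sharp gap: each homological filling function is either at most linear or at least of order $v\log v$.
\end{abstract}

\maketitle

\section{Introduction}

Let a group $\Gamma$ act freely and cocompactly on an $n$-connected complex. The \emph{filling function} $\FV^{n+1}(v)$ is the largest volume needed to fill an $n$-cycle of volume at most $v$, and $\Gamma$ satisfies a \emph{linear isoperimetric inequality in dimension $n$} if $\FV^{n+1}(v)=O(v)$. For $n=1$ this is equivalent to hyperbolicity \cite{gromov-hyp,gersten,kk}, and a great deal follows. Loops can be contracted by Dehn's algorithm, the group is of type $\mathrm{F}_\infty$ by a theorem of Rips \cite{gromov-hyp}, and linear inequalities hold in all higher dimensions by theorems of Lang and Mineyev \cite{lang,mineyev}.

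For $n\geq2$, linear inequalities are well understood in non-positive curvature, where they are governed by the rank. Building on work of Wenger \cite{wenger-rank} and of Lang, Stadler, and Urech \cite{lsu}, Peteranderl \cite{peteranderl} proved that they hold at and above the asymptotic rank in Hadamard spaces of finite asymptotic Nagata dimension. Cocompact Hadamard spaces are treated in \cite{cocompact}. For proper spaces with coning inequalities, Goldhirsch and Lang \cite{gl} relate linear filling of cycles of controlled density to other forms of higher rank hyperbolicity. All of this work relies on coning off cycles at a controlled cost, which cannot be done in a general group. Kielak and Nowak \cite[\S4]{kn} observed that the linear inequality had a geometric meaning only in dimension $1$, and posed the problem of characterising it geometrically in the other dimensions.

\medskip

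We solve this problem for \emph{exact} groups, that is, groups with Yu's property~A. This class contains all amenable, hyperbolic and linear groups, and is closed under subgroups and extensions \cite{bo,ghw}. We assume nothing about fillings in dimensions other than $n$. The volume, or \emph{mass}, $|c|$ of a chain $c$ is either its $\ell^1$-norm, for coefficients in $R=\Z$, or the size of its support, for coefficients in a commutative Noetherian ring $R$. The latter is the Hamming norm of \cite{kk,kn}.

Call an $n$-cycle $z$ \emph{$M$-locally minimal} if $|z-r|\geq|z|$ for every $n$-cycle $r$ with $|r|\leq M$. Such cycles play the role of closed local geodesics.

\begin{mainthm}{A}
Let $n\geq1$ and let $\Gamma$ be an exact group of type $\FP_{n+1}(R)$. The following are equivalent:
\begin{enumerate}
\item $\Gamma$ satisfies a linear isoperimetric inequality in dimension $n$.
\item For some $M\geq1$, the only $M$-locally minimal $n$-cycle is $0$.
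\end{enumerate}
\end{mainthm}

For integral or finite coefficients, (2) is a Dehn algorithm in dimension $n$: there is a finite list of $n$-cycles such that every non-zero $n$-cycle gets smaller upon subtracting a translate of one of them.

Our second characterisation identifies the obstruction to a linear inequality. A \emph{minimal sheet} is a connected pseudomanifold without boundary, made of copies of $(n+1)$-cells, in which every finite piece has least volume among the fillings of its boundary. It is \emph{amenable} if it has pieces with arbitrarily small ratio of perimeter to volume. See \S\ref{subsec:sheets} for the precise definition.

\begin{mainthm}{B}
Let $n\geq1$, let $R$ be $\Z$ with the absolute value or $\Z/2$, and let $\Gamma$ be an exact group of type $\FP_{n+1}(R)$. The following are equivalent:
\begin{enumerate}
\item $\Gamma$ satisfies a linear isoperimetric inequality in dimension $n$.
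\item There is no amenable minimal sheet of dimension $n+1$ over $\Gamma$.
\end{enumerate}
\end{mainthm}

Amenable minimal sheets thus take the place that flats have in non-positive curvature. For $n=1$, they should be compared with the least-area planes and laminations of Gromov \cite[\S6.8]{gromov-hyp} and of Mosher and Oertel \cite{mo}. We obtain them as ultralimits of chains that are hard to replace by smaller fillings. A linear version of this step, in which unbounded closed-range constants produce new kernel elements in an ultraproduct, is due to Bader and Sauer \cite[Lemma 32]{bs} and, for sequences of operators, to Marchand and Nowak \cite[Lemma 4.1]{mn}. Here the additional task is to keep the limit amenable.

\medskip

Next, we extend the theorems of Rips and of Lang from dimension $1$ to every dimension.

\begin{mainthm}{C}
Let $n\geq1$ and let $\Gamma$ be an exact group of type $\FP_{n+1}(R)$ which satisfies a linear isoperimetric inequality in dimension $n$. Then $\Gamma$ is of type $\FP_\infty(R)$, and satisfies a linear isoperimetric inequality in every dimension $k\geq n$.
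\end{mainthm}

The closest earlier result is due to Wenger \cite[Theorem 1.6]{wenger-rank}: in spaces with cone-type inequalities, isoperimetric inequalities with exponents arbitrarily close to $1$ pass to higher dimensions. In Theorem C there is no loss in the exponent, and the existence of fillings in higher dimensions is part of the conclusion.

\medskip

In dimension $1$, a subquadratic isoperimetric inequality implies a linear one \cite{gromov-hyp}. Brady and Forester \cite{bf} showed that isoperimetric exponents in higher dimensions are dense in $[1,\infty)$, so there is no gap on the polynomial scale. For a large class of groups, we find one on the logarithmic scale.

\begin{mainthm}{D}
Let $n\geq1$ and let $\Gamma$ be a group of type $\FP_{n+1}(R)$ which embeds in a finitely generated group of finite Assouad--Nagata dimension. Then either $\Gamma$ satisfies a linear isoperimetric inequality in dimension $n$, or there is $c>0$ such that $\FV^{n+1}(v)\geq c\,v\log v$ for all large $v$.
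\end{mainthm}

The order $v\log v$ is attained for every $n\geq2$ (Remark \ref{remk:sharp}). The embedding may be arbitrarily distorted, so Theorems C and D combine as follows.

\begin{maincor}{E}
Let $\Gamma$ be a subgroup of a hyperbolic group or of a mapping class group. If $\Gamma$ is of type $\FP_{n+1}(R)$ for some $n\geq1$, but not of type $\FP_\infty(R)$, then $\FV^{n+1}(v)\geq c\,v\log v$ for some $c>0$ and all large $v$.
\end{maincor}

This applies, for instance, to the subgroups of hyperbolic groups found by Llosa Isenrich and Py \cite{lp}.

All four theorems rest on Lemma \ref{lemm:cut}: in an exact group, a piece of bounded mass can be cut out of any chain while creating very little new boundary. Cutting a cycle and filling the cut is a method of Gromov \cite{gromov-fill} and Wenger \cite{wenger-euc}. Finding cheap cuts with property A is the idea behind metric sparsification and uniform local amenability \cite{ctwy,bnsww}. Decomposing a minimal filling at a single scale is the strategy of \cite{peteranderl}, and sparsification is combined with slicing in \cite{cocompact}. Lemma \ref{lemm:cut} bounds the mass of the piece, and not only its diameter. This is what allows us to do without cones.

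We do not know whether exactness can be omitted from Theorems A, B and C. Non-exact groups with finite classifying spaces do exist \cite{sapir}.

\subsection*{Outline of the paper}
Section \ref{sec:background} reviews filling functions and exactness. Section \ref{sec:cut} contains the cutting lemma and the resulting decomposition of chains. The two characterisations, Theorems A and B, are proved in Section \ref{sec:char}. Section \ref{sec:growth} treats propagation to higher dimensions (Theorem C) and the isoperimetric gap (Theorem D and Corollary E).

\subsection*{A remark on coefficients}
The normed ring $R$ is always of one of two kinds. In the \emph{integral case}, $R=\Z$ with the absolute value. In the \emph{Hamming case}, $R$ is a non-zero commutative Noetherian ring and $|t|=1$ for all $t\neq0$. In both cases the norm takes integer values.

\section{Background}\label{sec:background}

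\subsection{Filling functions}

Let $\Gamma$ be a finitely generated group with a left-invariant word metric $d$. An \emph{$m$-resolution} is an exact sequence of $R\Gamma$-modules
\[
C_m\xrightarrow{\partial}C_{m-1}\xrightarrow{\partial}\cdots\xrightarrow{\partial}C_0\rightarrow R\rightarrow0
\]
in which each $C_k$ is free with a chosen finite basis. The group is of type $\FP_m(R)$ if an $m$-resolution exists, and of type $\FP_\infty(R)$ if this holds for all $m$. The basic example is the cellular chain complex of the universal cover of a classifying space with finite $m$-skeleton.

A \emph{$k$-cell} is a translate $\sigma=\gamma e$ of a basis element $e$ of $C_k$, and its \emph{position} is $x_\sigma\coloneqq\gamma$. The \emph{mass} of a chain $c=\sum_\sigma c(\sigma)\sigma$ is $|c|\coloneqq\sum_\sigma|c(\sigma)|$. We write $\partial\sigma=\sum_\tau[\sigma:\tau]\tau$. Given a resolution, we fix integers $D,L\geq1$ such that
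\begin{itemize}
\item every $C_k$ has rank at most $D$, and $|\partial\sigma|\leq D$ for every cell $\sigma$;
\item $d(x_\sigma,x_\tau)\leq L$ whenever $[\sigma:\tau]\neq0$.
\end{itemize}
For $U\subseteq\Gamma$, let $c|_U$ be the restriction of $c$ to the cells with position in $U$. Then
\begin{equation}\label{eq:commutator}
\partial(c|_U)-(\partial c)|_U=\sum_{\sigma,\tau}\big(\mathbf 1_U(x_\sigma)-\mathbf 1_U(x_\tau)\big)\,c(\sigma)\,[\sigma:\tau]\,\tau.
\end{equation}

\begin{defi}
Let $n\geq1$ and fix an $(n+1)$-resolution. For an $n$-cycle $z$ and $v\geq0$, set
\begin{align*}
\Fill(z)&\coloneqq\min\{|b|\::\:b\in C_{n+1},\ \partial b=z\},\\
\FV^{n+1}(v)&\coloneqq\sup\{\Fill(z)\::\:z\in C_n,\ \partial z=0,\ |z|\leq v\}.
\end{align*}
We say that $\Gamma$ satisfies a \emph{linear isoperimetric inequality in dimension $n$} if there is $K\geq1$ such that $\Fill(z)\leq K|z|$ for all $n$-cycles $z$.
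\end{defi}

This property does not depend on the resolution. Indeed, given a second one $C'_\bullet$, there are $R\Gamma$-linear chain maps $f:C_\bullet\to C'_\bullet$ and $g:C'_\bullet\to C_\bullet$ and a homotopy $h$ with $gf-\mathrm{id}=\partial h+h\partial$ in degrees at most $n$. Each of these maps increases mass by at most a constant factor. If $b'$ fills $fz$, then $gb'-hz$ fills $z$.

\subsection{Cycles of small mass}\label{subsec:small}

For $k\geq1$, two $k$-cells are \emph{adjacent} if the supports of their boundaries meet. The \emph{components} of a $k$-chain $c$ are its restrictions to the connected components of its support. The boundaries of the components have pairwise disjoint supports, so the components of a cycle are cycles. The positions of the cells in any one component form a set of diameter at most $2L|c|$.

The following lemma is standard; compare \cite{fm}.

\begin{lemm}[Small cycles]\label{lemm:small}
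Let $k,M\geq1$ and let $C_\bullet$ be a $k$-resolution.
\begin{enumerate}
\item The $k$-cycles of mass at most $M$ span a finitely generated $R\Gamma$-module.
\item If $C_\bullet$ is extended to a $(k+1)$-resolution, then $\FV^{k+1}(M)<\infty$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $S$ be the finite set of $k$-cells with position within distance $2LM$ of the identity, and let $Y$ be the set of cycles of mass at most $M$ supported in $S$. Passing to components, every $k$-cycle of mass at most $M$ is a sum of at most $M$ translates of elements of $Y$. Since $R$ is Noetherian, the $R$-span of $Y$ has a finite generating set $y_1,\dots,y_p$. This proves (1).

For (2), it suffices to bound $\Fill$ on $Y$. In the integral case $Y$ is finite. In the Hamming case, choose a filling of each $y_j$. Every element of $Y$ then has a filling supported in the union of the supports of these $p$ chains.
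\end{proof}

\subsection{Exact groups}

By theorems of Higson and Roe \cite{hr} and of Ozawa \cite{ozawa} (see \cite[\S5.1]{bo}), $\Gamma$ is \emph{exact} if and only if the following holds. For every $\eta>0$, there are $S>0$ and probability measures $(\xi_x)_{x\in\Gamma}$ on $\Gamma$ such that $\xi_x$ is supported in the ball of radius $S$ around $x$, and $\|\xi_x-\xi_y\|_1\leq\eta$ whenever $d(x,y)\leq1$. Only the sizes of supports will matter to us.

\begin{defi}
For $\eta>0$, let $N_\Gamma(\eta)\in[1,\infty]$ be the least $N$ for which there is a countable family of functions $\phi_i:\Gamma\to[0,1]$, each supported on at most $N$ points, such that
\[
\sum_i\phi_i(x)=1\quad\textrm{and}\quad\sum_i|\phi_i(x)-\phi_i(y)|\leq\eta\,d(x,y)\qquad\textrm{for all }x,y\in\Gamma.
\]
\end{defi}

Taking $\phi_i(x)=\xi_x(i)$ for $i\in\Gamma$ shows that $N_\Gamma$ is finite-valued when $\Gamma$ is exact. This is the only consequence of exactness that we use.

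A finitely generated group $\Lambda$ has \emph{finite Assouad--Nagata dimension} if there are $p,c\geq1$ such that, for each $s\geq1$, it has a cover by sets of diameter at most $cs$ with the property that any set of diameter at most $s$ meets at most $p$ members. This does not depend on the word metric. Examples include hyperbolic groups \cite{ls}, mapping class groups \cite{hume} and polycyclic groups \cite{hp}.

\begin{lemm}[Exponential bound]\label{lemm:nagata}
Let $\Gamma$ be a finitely generated subgroup of a finitely generated group $\Lambda$ of finite Assouad--Nagata dimension. Then there is $\kappa>0$ such that $N_\Gamma(\eta)\leq e^{\kappa/\eta}$ for all $0<\eta\leq1$.
\end{lemm}

\begin{proof}
Choose a generating set of $\Lambda$ containing that of $\Gamma$, so that $d_\Lambda\leq d$ on $\Gamma$. Take a cover as above with $s=8p/\eta$. For each member $V$, let
\[
\psi_V(x)\coloneqq\max\{0,\,s/2-d_\Lambda(x,V)\}.
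\]
These functions are $1$-Lipschitz. At each point, at most $p$ of them are non-zero and their sum is at least $s/2$. Dividing by this sum gives functions $\phi_V$ with $\sum_V\phi_V=1$ and
\[
\sum_V|\phi_V(x)-\phi_V(y)|\leq\frac{2}{s/2}\sum_V|\psi_V(x)-\psi_V(y)|\leq\frac{8p}{s}\,d_\Lambda(x,y)=\eta\,d_\Lambda(x,y).
\]
Their supports have diameter at most $(c+1)s$, and balls in $\Lambda$ grow at most exponentially. Now restrict the $\phi_V$ to $\Gamma$.
\end{proof}

\section{Cutting chains}\label{sec:cut}

In this section we fix an $(n+1)$-resolution, with $n\geq1$. We define the cost of cutting a piece out of a chain in \S\ref{subsec:subchains}, find cheap pieces of bounded mass in \S\ref{subsec:cheap}, and iterate in \S\ref{subsec:decomp}.

\subsection{Subchains and their cost}\label{subsec:subchains}

\begin{defi}
Let $a,b\in C_{n+1}$. We call $a$ a \emph{subchain} of $b$ if $|a|+|b-a|=|b|$. The \emph{cost} of $a$ in $b$ is
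\[
E_b(a)\coloneqq|\partial a|+|\partial b-\partial a|-|\partial b|\geq0.
\]
The chain $b$ is \emph{minimal} if $|b|=\Fill(\partial b)$.
\end{defi}

In the Hamming case, subchains are restrictions of $b$ to sets of cells. In the integral case, $a$ is a subchain of $b$ exactly when each $a(\sigma)$ lies between $0$ and $b(\sigma)$.

\begin{lemm}[Heredity]\label{lemm:hered}
Every subchain $a$ of a minimal chain $b$ is minimal. In particular, $\partial a\neq0$ if $a\neq0$.
\end{lemm}

\begin{proof}
If $\partial w=\partial a$, then $b-a+w$ fills $\partial b$. Hence $|b|\leq|b-a|+|w|=|b|-|a|+|w|$, and $|a|\leq|w|$.
\end{proof}

\subsection{Cheap subchains of bounded mass}\label{subsec:cheap}

From now until the end of the section, assume that $N_\Gamma$ is finite-valued. For $0<\eps\leq1$, set
\begin{equation}\label{eq:M}
M(\eps)\coloneqq\frac{6D^2}{\eps}\,N_\Gamma\!\left(\frac{\eps}{4DL}\right).
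\end{equation}

\begin{lemm}[Cutting]\label{lemm:cut}
Let $0<\eps\leq1$. Every non-zero $b\in C_{n+1}$ has a non-zero subchain $a$ such that
\[
|a|\leq M(\eps)\quad\textrm{and}\quad E_b(a)\leq\eps|a|.
\]
\end{lemm}

\begin{proof}
Write $\eta\coloneqq\eps/(4DL)$, $N\coloneqq N_\Gamma(\eta)$ and $M\coloneqq M(\eps)$. We first find a cheap subchain with small support, and then reduce its multiplicities.

For $U\subseteq\Gamma$, the masses of $(\partial b)|_U$ and $\partial b-(\partial b)|_U$ add up to $|\partial b|$. The triangle inequality and \eqref{eq:commutator} therefore give
\begin{align*}
E_b(b|_U)&\leq2\,\big|\partial(b|_U)-(\partial b)|_U\big|\\
&\leq2\sum_{\sigma,\tau}|b(\sigma)|\cdot\big|[\sigma:\tau]\big|\cdot\big|\mathbf 1_U(x_\sigma)-\mathbf 1_U(x_\tau)\big|.
\end{align*}
Let $(\phi_i)$ be as in the definition of $N_\Gamma(\eta)$, and let $b_{i,t}$ be the restriction of $b$ to $\{\phi_i>t\}$. Integrating over $t\in(0,1)$ and summing over $i$, we get
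\begin{align*}
\sum_i\int_0^1E_b(b_{i,t})\,dt
&\leq2\sum_{\sigma,\tau}|b(\sigma)|\cdot\big|[\sigma:\tau]\big|\sum_i|\phi_i(x_\sigma)-\phi_i(x_\tau)|\\
&\leq2DL\eta\,|b|=\frac\eps2\sum_i\int_0^1|b_{i,t}|\,dt.
\end{align*}
Since $b\neq0$, there is a non-zero $a'=b_{i,t}$ with $E_b(a')\leq\frac\eps2|a'|$. It is a subchain of $b$ supported on at most $DN$ cells. If $|a'|\leq M$, which is automatic in the Hamming case, take $a=a'$.

Otherwise we are in the integral case and $\lambda\coloneqq M/|a'|$ lies in $(0,1)$. Let $a$ be obtained from the real chain $\lambda a'$ by rounding every coefficient towards zero. Then $a$ is a subchain of $b$, and
\[
|a-\lambda a'|\leq DN,\qquad M-DN\leq|a|\leq M.
\]
In particular $a\neq0$. The formula defining $E_b$ makes sense for real chains. It defines a convex, $2D$-Lipschitz function with $E_b(0)=0$. Since $\eps M=6D^2N$, we conclude that
\[
E_b(a)\leq\lambda E_b(a')+2D^2N\leq\frac{\eps M}{2}+2D^2N=5D^2N\leq\eps(M-DN)\leq\eps|a|.\qedhere
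\]
\end{proof}

\subsection{Decomposing a chain}\label{subsec:decomp}

\begin{lemm}[Decomposition]\label{lemm:decomp}
Let $0<\eps\leq1$. Every $b\in C_{n+1}$ is a sum of non-zero subchains $a_1,\dots,a_p$, each of mass at most $M(\eps)$, such that
\[
\sum_i|a_i|=|b|\quad\textrm{and}\quad\sum_i|\partial a_i|\leq|\partial b|+\eps|b|.
\]
\end{lemm}

\begin{proof}
We use induction on $|b|$, taking the empty sum when $b=0$. If $b\neq0$, let $a_1$ be given by Lemma \ref{lemm:cut}, and decompose $b-a_1=a_2+\dots+a_p$ by induction. Then $\sum_i|a_i|=|b|$, which forces each $a_i$ to be a subchain of $b$. Moreover,
\[
\sum_i|\partial a_i|\leq|\partial a_1|+|\partial b-\partial a_1|+\eps|b-a_1|\leq|\partial b|+\eps|a_1|+\eps|b-a_1|=|\partial b|+\eps|b|.\qedhere
\]
\end{proof}

\section{Characterisations of linear filling}\label{sec:char}

We prove Theorem A in \S\ref{subsec:dehn} by cutting a minimal filling once. Sheets are defined in \S\ref{subsec:sheets}. Theorem B, which requires cutting at all scales simultaneously, is proved in \S\ref{subsec:limit}. Throughout, cycles and sheets refer to an arbitrary fixed $(n+1)$-resolution.

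\subsection{Dehn's algorithm for cycles}\label{subsec:dehn}

\begin{mainthm}{A}
Let $n\geq1$ and let $\Gamma$ be an exact group of type $\FP_{n+1}(R)$. The following are equivalent:
\begin{enumerate}
\item $\Gamma$ satisfies a linear isoperimetric inequality in dimension $n$.
\item For some $M\geq1$, the only $M$-locally minimal $n$-cycle is $0$.
\end{enumerate}
\end{mainthm}

\begin{proof}
$(2)\Rightarrow(1)$. The mass of any non-zero $n$-cycle can be lowered by subtracting a cycle of mass at most $M$. Masses are integers, so an $n$-cycle $z$ is a sum of at most $|z|$ such cycles. Thus $\Fill(z)\leq\FV^{n+1}(M)\,|z|$, and $\FV^{n+1}(M)$ is finite by Lemma \ref{lemm:small}.

$(1)\Rightarrow(2)$. Let $K\geq1$ be an isoperimetric constant and let $\eps\coloneqq1/(2K)$. Let $z$ be a non-zero $n$-cycle and $b$ a minimal filling of $z$. Take the subchain $a$ of $b$ given by Lemma \ref{lemm:cut}, and set $r\coloneqq\partial a$. Then $|r|\leq DM(\eps)$. By Lemma \ref{lemm:hered}, we have $r\neq0$ and $|a|=\Fill(r)\leq K|r|$. Hence
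\[
|z-r|=|z|-|r|+E_b(a)\leq|z|-|r|+\eps K|r|=|z|-\tfrac12|r|<|z|.
\]
So (2) holds with $M=DM(\eps)$.
\end{proof}

\begin{remk}
\begin{enumerate}
\item The quantity $|z-r|-|z|$ is additive over the components of $r$, so it suffices to test cycles $r$ with connected support. In the integral case, or if $R$ is finite, there are finitely many of these of mass at most $M$ up to translation. They form the finite list mentioned in the introduction.
\item Kielak and Nowak allow the Hamming norm with coefficients in any abelian group $A$. For $\Gamma$ of type $\FP_{n+1}(\Z)$, the proof of Theorem A applies to $C_\bullet\otimes_\Z A$. Only Lemma \ref{lemm:small}(2) needs a different argument: if $h$ is a $\Z$-linear contraction of $C_\bullet$, then a cycle supported in $S$ has a filling supported in the union of the supports of the chains $h\sigma$, for $\sigma\in S$.
\end{enumerate}
\end{remk}

For comparison, here is an elementary criterion which holds without exactness. Its moves have bounded displacement, but no bound on their size.

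\begin{prop}
In the Hamming case, a group of type $\FP_{n+1}(R)$ satisfies a linear isoperimetric inequality in dimension $n$ if and only if there is $\rho>0$ with the following property. For every $n$-cycle $z$, there is an $(n+1)$-chain $c$, supported within distance $\rho$ of the support of $z$, such that $|z-\partial c|\leq|z|/2$.
\end{prop}

\begin{proof}
Any such $c$ has mass at most $D\beta|z|$, where $\beta$ is the size of a ball of radius $\rho$. Iterating gives $\Fill(z)\leq2D\beta|z|$.

Conversely, let $b$ fill $z\neq0$ with $|b|\leq K|z|$. Let $U_j$ be the $jL$-neighbourhood of the set of positions of cells of $z$, so that $z=(\partial b)|_{U_j}$. Two points at distance at most $L$ are separated by at most one $U_j$. Hence \eqref{eq:commutator} gives $\sum_{j\geq1}|z-\partial(b|_{U_j})|\leq DK|z|$. So $c=b|_{U_j}$ works for some $j\leq\lceil2DK\rceil$.
\end{proof}

\subsection{Minimal sheets}\label{subsec:sheets}

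For the rest of this section, $R$ is $\Z$ with the absolute value, or $\Z/2$. A \emph{unit chain} is a chain of mass $1$, that is, $\pm\sigma$ for a cell $\sigma$. Every chain $c$ is a sum of $|c|$ unit chains, uniquely up to order. Conversely, if no two members of a finite family of unit chains add up to zero, then the mass of its sum is the size of the family.

\begin{defi}
A \emph{tiled complex} is a set $P$ of \emph{tiles} with the following structure.
\begin{itemize}
\item Each tile is labelled by a unit $(n+1)$-chain.
\item A tile with label $u$ has $|\partial u|$ \emph{sides}, labelled by the unit $n$-chains that make up $\partial u$.
\item Some of the sides are matched in pairs, and the labels of two matched sides add up to zero.
\end{itemize}
We view $P$ as a graph of degree at most $D$, with one edge for each matched pair. For a finite set $Q\subseteq P$, let $[Q]$ be the sum of the labels of its tiles. Let $\per(Q)$ be the number of sides of tiles in $Q$ that are not matched to a side of a tile in $Q$.

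A \emph{minimal sheet} of dimension $n+1$ over $\Gamma$ is a non-empty connected tiled complex $P$ in which every side is matched and $\Fill(\partial[Q])=\#Q$ for every finite $Q\subseteq P$. It is \emph{amenable} if the infimum of $\per(Q)/\#Q$ over non-empty finite sets $Q\subseteq P$ is zero.
\end{defi}

We always have $|\partial[Q]|\leq\per(Q)$, so a minimal sheet is infinite. If the resolution comes from a simplicial complex $X$, then gluing the tiles along matched sides gives a pseudomanifold without boundary, oriented if $R=\Z$, with a volume-minimising map to $X$. For a closed hyperbolic surface group and $n=1$, the hyperbolic plane is a minimal sheet. So the word ``amenable'' cannot be removed from Theorem B.

\subsection{Proof of Theorem B}\label{subsec:limit}

The next lemma assembles a minimal chain with small boundary into a tiled complex that looks amenable from one of its tiles.

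\begin{lemm}[Finite approximations]\label{lemm:approx}
Suppose that $\Gamma$ is exact and does not satisfy a linear isoperimetric inequality in dimension $n$. Set $\eps_j\coloneqq\frac12 4^{-j}$. For every $k\geq1$, there are a finite tiled complex $P_k$ and a tile $p_k\in P_k$ such that:
\begin{enumerate}
\item $\Fill(\partial[Q])=\#Q$ for every $Q\subseteq P_k$.
\item All sides of all tiles within distance $k$ of $p_k$ are matched.
\item For each $1\leq j\leq k$, the tile $p_k$ lies in a connected set $Q$ with $\#Q\leq M(\eps_j)$ and $\per(Q)\leq2^{2-j}\,\#Q$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\delta\coloneqq\frac13(4(D+1))^{-k}$. By assumption, there is a non-zero minimal chain $b$ with $|\partial b|\leq\delta|b|$. Let $P_k$ have one tile for each of the $|b|$ unit chains making up $b$. For every $Q\subseteq P_k$, the chain $[Q]$ is a subchain of $b$ of mass $\#Q$. Thus (1) follows from Lemma \ref{lemm:hered}, however the sides are matched.

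Apply Lemma \ref{lemm:decomp} to $b$ with $\eps_k$, then to each resulting piece with $\eps_{k-1}$, and so on down to $\eps_1$. Masses add up at each stage, so these decompositions are realised by partitions $\mathcal Q_k,\dots,\mathcal Q_1$ of $P_k$, each refining the previous one. The classes of $\mathcal Q_j$ have at most $M(\eps_j)$ tiles, and
\begin{equation}\label{eq:scales}
\sum_{Q\in\mathcal Q_j}|\partial[Q]|\leq(\delta+\eps_j+\dots+\eps_k)\,|b|\leq4^{-j}|b|.
\end{equation}
Set also $\mathcal Q_{k+1}\coloneqq\{P_k\}$.

We now match sides, starting from the smallest scale. For $j=1,\dots,k+1$ in turn, and within each class $Q\in\mathcal Q_j$, match pairs of still unmatched sides with opposite labels until no such pair remains. After step $j$, the labels of the unmatched sides in $Q$ add up to $\partial[Q]$ and no two of them cancel, so there are exactly $|\partial[Q]|$ of them. In the end, $P_k$ has $|\partial b|$ unmatched sides, and $\per(Q)\leq|\partial[Q]|$ for every class $Q$ of every $\mathcal Q_j$.

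For a tile $p$ and $j\leq k$, let $Q_j(p)$ be the connected component of $p$ in the subgraph induced on its $\mathcal Q_j$-class. The perimeter of a class is the sum of the perimeters of its components, so \eqref{eq:scales} gives
\[
\sum_{p\in P_k}\frac{\per(Q_j(p))}{\#Q_j(p)}=\sum_{Q\in\mathcal Q_j}\per(Q)\leq4^{-j}|b|.
\]
The $p$-th term therefore exceeds $2^{2-j}$ for at most $2^{-j-2}|b|$ tiles $p$. Summing over $j$, at most $|b|/4$ tiles fail (3). At most $(D+1)^k|\partial b|\leq|b|/12$ tiles fail (2). Any of the remaining tiles can be taken as $p_k$.
\end{proof}

\begin{mainthm}{B}
Let $n\geq1$, let $R$ be $\Z$ with the absolute value or $\Z/2$, and let $\Gamma$ be an exact group of type $\FP_{n+1}(R)$. The following are equivalent:
\begin{enumerate}
\item $\Gamma$ satisfies a linear isoperimetric inequality in dimension $n$.
\item There is no amenable minimal sheet of dimension $n+1$ over $\Gamma$.
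\end{enumerate}
\end{mainthm}

\begin{proof}
$(1)\Rightarrow(2)$. If $K$ is an isoperimetric constant, then every finite subset $Q$ of a minimal sheet satisfies $\#Q=\Fill(\partial[Q])\leq K\per(Q)$.

$(2)\Rightarrow(1)$. Suppose that (1) fails, and let $(P_k,p_k)$ be given by Lemma \ref{lemm:approx}. Translating all labels in $P_k$, we may assume that the label of $p_k$ has position $1\in\Gamma$. For an integer $\rho\geq0$, consider the ball of radius $\rho$ around $p_k$, with its labels and the matchings among its tiles. It has at most $(D+1)^\rho$ tiles, whose labels have positions within distance $2L\rho$ of $1$. Hence there are only finitely many possibilities for it up to rooted isomorphism.

Fix a non-principal ultrafilter $\mathcal U$ on the positive integers, and let $B_\rho$ be the isomorphism type that occurs for a set of indices $k$ belonging to $\mathcal U$. Then $B_\rho$ is the ball of radius $\rho$ in $B_{\rho+1}$. The increasing union $P$ of the $B_\rho$ is a connected tiled complex, and each ball around its root is isomorphic to the corresponding ball in $P_k$ for infinitely many $k$.

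By Lemma \ref{lemm:approx}(2), all sides in $P$ are matched, and by Lemma \ref{lemm:approx}(1), $P$ is a minimal sheet. For fixed $j$, the set given by Lemma \ref{lemm:approx}(3) lies within distance $M(\eps_j)$ of $p_k$, a bound independent of $k$. So $P$ contains a non-empty finite set $Q$ with $\per(Q)\leq2^{2-j}\,\#Q$. As $j$ is arbitrary, $P$ is amenable.
\end{proof}

\section{Propagation and growth}\label{sec:growth}

We give two further applications of Section \ref{sec:cut}. In \S\ref{subsec:prop} we cut cycles of dimension $n+1$ to prove Theorem C. In \S\ref{subsec:gap} we keep track of the size of $M(\eps)$ to prove Theorem D.

\subsection{Propagation to higher dimensions}\label{subsec:prop}

\begin{mainthm}{C}
Let $n\geq1$ and let $\Gamma$ be an exact group of type $\FP_{n+1}(R)$ which satisfies a linear isoperimetric inequality in dimension $n$. Then $\Gamma$ is of type $\FP_\infty(R)$, and satisfies a linear isoperimetric inequality in every dimension $k\geq n$.
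\end{mainthm}

\begin{proof}
By induction, it suffices to show that $\Gamma$ is of type $\FP_{n+2}(R)$ and satisfies a linear inequality in dimension $n+1$. Fix an $(n+1)$-resolution with isoperimetric constant $K\geq1$ in dimension $n$. Set $\eps\coloneqq1/K$ and $M\coloneqq2M(\eps)$.

Let $z\in C_{n+1}$ be a non-zero cycle. Since $\partial z=0$, we have $E_z(a)=2|\partial a|$ for every $a$. Lemma \ref{lemm:cut} therefore gives a non-zero subchain $a$ of $z$ with $|a|\leq M(\eps)$ and $2|\partial a|\leq\eps|a|$. By the linear inequality, the $n$-cycle $\partial a$ has a filling $w$ with $|w|\leq K|\partial a|\leq|a|/2$. Then $r\coloneqq a-w$ is an $(n+1)$-cycle of mass at most $M$, and
\[
|z-r|\leq|z-a|+|w|\leq|z|-\tfrac12|a|<|z|.
\]
Repeating this, we write $z$ as a sum of at most $|z|$ cycles of mass at most $M$.

By Lemma \ref{lemm:small}(1), the kernel of $\partial:C_{n+1}\to C_n$ is thus a finitely generated $R\Gamma$-module. So the resolution extends to an $(n+2)$-resolution. In it, every $(n+1)$-cycle satisfies $\Fill(z)\leq\FV^{n+2}(M)\,|z|$, and $\FV^{n+2}(M)$ is finite by Lemma \ref{lemm:small}(2).
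\end{proof}

For some classes of groups, this determines which of them satisfy a linear inequality in some dimension.

\begin{coro}
Let $\Gamma$ be a finitely generated torsion-free group which is linear or elementary amenable. Then $\Gamma$ satisfies an integral linear isoperimetric inequality in some dimension $n\geq1$ if and only if it is of type $\FP$.
\end{coro}

\begin{proof}
The group is exact \cite{bo,ghw}, so a linear inequality makes it of type $\FP_\infty(\Z)$ by Theorem C. Kropholler \cite{kropholler} proved that torsion-free linear or elementary amenable groups of type $\FP_\infty(\Z)$ have finite cohomological dimension. So $\Gamma$ is of type $\FP$.

Conversely, suppose that $\Gamma$ is of type $\FP$, and take an $(n+1)$-resolution with $n\geq\max\{1,\operatorname{cd}\Gamma\}$. Then $\partial C_n$ is projective, so there is a $\Z\Gamma$-linear projection of $C_n$ onto the $n$-cycles. It lifts to a $\Z\Gamma$-linear map $C_n\to C_{n+1}$, which fills every cycle and increases mass by at most a constant factor.
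\end{proof}

\begin{remk}
\begin{enumerate}
\item In the integral case of Theorem C, a finitely presented $\Gamma$ is of type $\mathrm F_\infty$ \cite[Chapter VIII]{brown}. Its homotopical Dehn functions $\delta^{k}$ are then linear for all $k\geq\max\{n,2\}$, since $\delta^k\preceq\FV^{k+1}$ for $k\geq2$ (see \cite{abdy}).
\item Linear inequalities do not propagate downwards: for $n\geq2$, the group $\Z^n$ satisfies one in dimension $n$ but not in dimension $n-1$.
\item The proof terminates because masses are integers. We do not know whether Theorem C holds for real chains with the $\ell^1$-norm.
\end{enumerate}
\end{remk}

\subsection{The isoperimetric gap}\label{subsec:gap}

\begin{mainthm}{D}
Let $n\geq1$ and let $\Gamma$ be a group of type $\FP_{n+1}(R)$ which embeds in a finitely generated group of finite Assouad--Nagata dimension. Then either $\Gamma$ satisfies a linear isoperimetric inequality in dimension $n$, or there is $c>0$ such that $\FV^{n+1}(v)\geq c\,v\log v$ for all large $v$.
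\end{mainthm}

\begin{proof}
Suppose that the linear inequality fails. Then $\Gamma$ is infinite. Indeed, a finite group has finitely many cells, which settles the Hamming case; in the integral case, the surjection from $C_{n+1}$ onto the free abelian group of $n$-cycles has a linear section.

By Lemma \ref{lemm:nagata} and \eqref{eq:M}, there is $\kappa'>0$ such that $2M(\eps)\leq e^{\kappa'/\eps}$ for all $0<\eps\leq1$. Let $v\geq e^{\kappa'}$ and set $\eps\coloneqq\kappa'/\log v$. Choose a non-zero minimal chain $b$ with $|\partial b|\leq\eps|b|$, and decompose it by Lemma \ref{lemm:decomp}. Then $\sum_i|\partial a_i|\leq2\eps\sum_i|a_i|$, so one of the pieces, say $a$, satisfies $|\partial a|\leq2\eps|a|$. By Lemma \ref{lemm:hered}, $a$ is minimal and
\[
1\leq|\partial a|\leq2\eps|a|\leq2M(\eps)\leq v.
\]

Let $q\coloneqq\lfloor v/|\partial a|\rfloor$, so that $q\geq v/(2|\partial a|)$. Since $\Gamma$ is infinite, we can choose translates $z_1,\dots,z_q$ of $\partial a$ whose sets of positions are pairwise more than $2L(q|a|+1)$ apart. Their sum $z$ has mass at most $v$. Let $w$ be a minimal filling of $z$; then $|w|\leq q|a|$.

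By \S\ref{subsec:small}, the boundary of each component of $w$ is a restriction of $z$, and its positions form a set of diameter at most $2L(q|a|+1)$. It is therefore a restriction of a single $z_i$. Grouping the components accordingly, we obtain fillings of $z_1,\dots,z_q$ with disjoint supports, each of mass at least $\Fill(\partial a)=|a|$. Hence
\[
\FV^{n+1}(v)\geq|w|\geq q|a|\geq\frac{v\,|a|}{2|\partial a|}\geq\frac{v}{4\eps}=\frac{v\log v}{4\kappa'}.\qedhere
\]
\end{proof}

\begin{maincor}{E}
Let $\Gamma$ be a subgroup of a hyperbolic group or of a mapping class group. If $\Gamma$ is of type $\FP_{n+1}(R)$ for some $n\geq1$, but not of type $\FP_\infty(R)$, then $\FV^{n+1}(v)\geq c\,v\log v$ for some $c>0$ and all large $v$.
\end{maincor}

\begin{proof}
The ambient group has finite Assouad--Nagata dimension \cite{ls,hume}, so $N_\Gamma$ is finite-valued by Lemma \ref{lemm:nagata}. The proof of Theorem C thus applies and rules out a linear inequality in dimension $n$. Now apply Theorem D.
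\end{proof}

\begin{remk}\label{remk:sharp}
The following well-known examples show that Theorem D is sharp in the integral case for every $n\geq2$. Let $\Gamma=\Z^n\rtimes_A\Z$, where $A\in\mathrm{SL}_n(\Z)$ has an eigenvalue of modulus greater than $1$. This group is polycyclic, so it has finite Assouad--Nagata dimension \cite{hp}. It is also the fundamental group of a closed orientable aspherical $(n+1)$-manifold, which we triangulate.

The $(n+1)$-chains $b$ of the universal cover are the finitely supported integer functions on the dual graph. They are all minimal, and $|\partial b|$ is the $\ell^1$-norm of the gradient of $b$. Since $\Gamma$ is amenable, there is no linear inequality in dimension $n$. Since $\Gamma$ has exponential growth, the inequality of Coulhon and Saloff-Coste \cite{csc} bounds the size of a finite set of simplices with boundary mass $u\geq1$ by a constant times $u\log(2u)$. Summing over the level sets of the positive and negative parts of $b$ gives $\FV^{n+1}(v)=O(v\log v)$.
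\end{remk}

\end{document}
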